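\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\mathfrak e}
\newcommand{\cS}{\mathcal S}
\newcommand{\II}{\mathit{II}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\mean}{mean}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The signatures of automorphic products of singular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that some even lattice of signature $(n,2)$, $n\geq3$, carries a holomorphic automorphic product of singular weight if and only if $n\in\{3,4,5,6,8,10,12,14,18,26\}$. Nothing is assumed about the lattice or the principal part of the input. For $n=5$ we construct a product of weight $3/2$. It is a counterexample to a conjecture of Sun, Wang and Williams, which we prove for every other $n$. For $n>10$ we determine all such products. Up to equivalence there are five.
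\end{abstract}

\section{Introduction}

A non-constant holomorphic modular form for a lattice of signature $(n,2)$, $n\geq 3$, has weight at least $n/2-1$. Few of Borcherds' automorphic products \cite{B98} are holomorphic of this singular weight, and the problem of finding them goes back to \cite{B95}.

Dittmann, Hagemeier and Schwagenscheidt \cite{DHS} solved it for simple lattices of square free level and inputs with non-negative principal part. They obtained four products, with $n=4,6,10,26$. (Our quadratic forms are the negatives of theirs.) Simple lattices of arbitrary level were treated in \cite{OS}, and classes of reflective products in \cite{S06,S17,D,DSW}. For arbitrary lattices, Wang and Williams \cite{WW2} proved that $n\leq20$ or $n=26$, with a unique product for $n=26$. Li and Wang \cite{LW} proved that there are only finitely many products up to equivalence. Sun, Wang and Williams \cite{SWW} found all products on lattices that split two unimodular hyperbolic planes. For these lattices
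\[
n\in\{3,4,6,8,10,12,14,18,26\},
\]
and after their Corollary 1.8 they conjecture that the same holds for all lattices. This expectation also appears in \cite{WW2}.

We drop all three hypotheses of \cite{DHS} and determine the possible signatures. The conjecture fails for exactly one value (cf.\ Theorem \ref{thm:main}):

\medskip\noindent
\textit{A holomorphic automorphic product of singular weight exists on some even lattice of signature $(n,2)$, $n\geq 3$, if and only if}
\[
n\in\{3,4,5,6,8,10,12,14,18,26\}.
\]
\textit{For lattices of square free level the possible values are $4,6,8,10,14,18,26$.}
\medskip

For $n>10$ we obtain a complete classification (cf.\ Theorem \ref{thm:five}):

\medskip\noindent
\textit{Up to constant factors and rational similitudes, the holomorphic automorphic products of singular weight with $n>10$ are the twisted denominator functions $\Psi_g$ of the fake monster algebra for the following cycle shapes $g$.}
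\[
\begin{array}{|c||c|c|c|c|c|}\hline
g&1^{24}&1^82^8&1^63^6&2^{12}&1^42^24^4\\\hline
n&26&18&14&14&12\\\hline
\text{level }N\text{ of }g&1&2&3&4&4\\\hline
\end{array}
\]
These five products are known \cite{B92,B95,S06,WW1}. What is new is that there are no others, on any lattice. We do not determine the full list of products for $n\leq10$.

The proofs rest on the restriction $f$ of the product to a one-dimensional cusp where it does not vanish. Such cusps were used for maximal lattices and lattices of prime level in \cite{WW1}. For odd $n$ the exponents of $f$ lie in finitely many square classes. This shows that for odd $n\geq7$ there are no non-zero modular forms of singular weight at all (cf.\ Theorem \ref{thm:odd}). For even $n$ we show that $f$ vanishes only at cusps, and to order at most one. If $n>10$, the valence formula leaves five eta products, from which we recover the automorphic product. The last section contains the new example (cf.\ Theorem \ref{thm:new}):

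\medskip\noindent
\textit{The lattice $\II_{1,1}(2)^{2}\oplus A_1(2)^{3}$ carries a holomorphic automorphic product of weight $3/2$.}

\section{Expansions of modular forms of singular weight}

Let $L$ be an even lattice of signature $(n,2)$, $n\geq3$. Put $V=L\otimes\Q$ and $k=n/2-1$. We write $v^2=(v,v)$, $e(x)=e^{2\pi ix}$ and $q=e(\tau)$, and $L'$ for the dual lattice. Modular forms on $V$ are holomorphic and transform under a subgroup $\Gamma\subset O^+(L)$ of finite index, with a multiplier system of finite order.

We call a non-zero modular form $\Psi$ of weight $k$ \emph{special} if its zero set is a union of divisors $\nu^\perp$ with $\nu\in V$, $\nu^2>0$. These divisors are its \emph{mirrors} and the vectors $\nu$ are its \emph{normals}. Every holomorphic automorphic product of singular weight is special. Two forms are \emph{equivalent} if they differ by a constant factor and a rational similitude.

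\begin{theorem}[{\cite[Theorems 1.2 and 1.4]{WW2}}]\label{thm:WW}
A special form has simple zeros and changes sign under the reflection in each mirror. These reflections preserve a common lattice in $V$.
\end{theorem}

In particular a product of two such reflections has integral trace. So any two normals satisfy
\begin{equation}\label{trace}
4(\nu_1,\nu_2)^2/(\nu_1^2\nu_2^2)\in\Z .
\end{equation}

Let $\Psi\neq0$ be any modular form of weight $k$. Choose isotropic $u_1,u_1^*\in V$ with $(u_1,u_1^*)=-1$ and let $K$ be their orthogonal complement. The map $Z\mapsto u_1^*+Z+\frac12Z^2u_1$ identifies the symmetric domain with $K_\R+iC$, where $C$ is a cone of vectors of negative norm. There
\[
\Psi=\sum_{\lambda\in K}a(\lambda)e^\lambda,\qquad e^\lambda=e(-(\lambda,Z)).
\]
As the weight is singular, the support $\cS=\{\lambda:a(\lambda)\neq0\}$ lies in $\partial C$. It contains a non-zero vector and is stable under an arithmetic subgroup of $O(K)$. Hence the rays through its elements are dense in $\partial C$.

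Now choose isotropic $u_2,u_2^*\in K\cap\overline C$ with $(u_2,u_2^*)=-1$. Let $W$ be their complement in $K$, a positive definite space of dimension $2k$. Put $J=\Q u_1+\Q u_2$, $Z=\tau u_2^*+\omega u_2-z$, and $\lambda_x=u_2^*+x+\frac12x^2u_2$ for $x\in W$. Then
\begin{equation}\label{FJ}
\Psi=f(\tau)+\sum_{m>0}\phi_m(\tau,z)e(m\omega),\qquad
\phi_m=\sum_{x\in W}a(m\lambda_x)\,q^{mx^2/2}e(m(x,z)).
\end{equation}
We call $f=\sum_ta(tu_2)q^t$ the \emph{boundary value} at $J$. Every isotropic $u_1$ lies in a plane $J$ with $f\neq0$, since we may take $u_2\in\cS$.

Changing the basis of $J$ by an element of $\SL_2(\Q)$ transforms $f$ and the $\phi_m$ by the usual slash operators of weight $k$. The coefficients $a(m\lambda_x)$ are periodic in $x$, so $\phi_m$ is a linear combination of theta series. The basis $(-u_2,u_1)$ corresponds to $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. By Poisson summation, the coefficient of $\phi_m|S$ at $y\in W$ is
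\begin{equation}\label{poisson}
(im)^{-k}\mean_x\ a(m\lambda_x)e(-m(x,y)),
\end{equation}
where $\mean$ denotes the sum per unit volume.

Suppose that $\Psi$ is special. Its mirrors form finitely many $\Gamma$-orbits, so the primitive normals in $L$ have bounded norm. On a mirror with $(\nu,u_1)\neq0$ we have $-(\operatorname{Im}Z)^2\leq\nu^2/(\nu,u_1)^2$. Thus there is a constant $T$ such that
\begin{equation}\label{far}
\text{a mirror $\nu^\perp$ that meets the region $-(\operatorname{Im}Z)^2>T$ has }(\nu,u_1)=0 .
\end{equation}
The mirrors with $(\nu,u_1)=0$ are affine hyperplanes in the tube. Those of a given direction form a discrete periodic family, closed under its own reflections. Such a family has the form $(\alpha,Z)\in c+\Z$ with $\alpha\in K$ and $c\in\Q$. We call $\pm\alpha$ \emph{roots} and put $\alpha^\vee=2\alpha/\alpha^2$. For $\lambda\in\cS$, Theorem \ref{thm:WW} gives
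\begin{equation}\label{refl}
(\lambda,\alpha^\vee)\in\Z,\qquad a(\sigma_\alpha\lambda)=-e(-c(\lambda,\alpha^\vee))\,a(\lambda).
\end{equation}
The hyperplanes $\alpha^\perp$ are locally finite in $C$. Let $\mathcal W$ be the group generated by the reflections $\sigma_\alpha$, and let $P$ be a chamber. A root is positive if $(\alpha,P)<0$, and simple if moreover $\alpha^\perp$ is a wall of $P$.

For automorphic products the next statement follows from an argument of Borcherds, also used in \cite[Section 5]{DHS}. We prove it without assuming a product expansion.

\begin{proposition}\label{prop:den}
Let $\Psi$ be special with $a(0)=0$. There is $\rho\in\cS\cap\overline P$ with the following properties.
\begin{enumerate}
\item $(\rho,\alpha)=-\alpha^2/2$ for every simple root $\alpha$.
\item For $w\in\mathcal W$, the vector $w\rho-\rho$ is the sum of the positive roots separating $P$ from $wP$.
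\item $\cS\cap\overline P\subset\Z_{>0}\,\rho$, and $\cS=\mathcal W(\cS\cap\overline P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{far}, $\Psi$ has no zeros on the tube over the convex set $\{Y\in P:-Y^2>T\}$. There it equals $e^{\rho_P}$ times the exponential of a periodic function, for a unique $\rho_P\in K$. For rational $Y\in P$ and generic $X\in K_\R$, apply the argument principle to the periodic function $t\mapsto\Psi(X+tY)$. This gives
\begin{equation}\label{min}
\min_{\lambda\in\cS}\,-(\lambda,Y)=-(\rho_P,Y).
\end{equation}
Hence $\rho=\rho_P$ lies in $\cS$, so it is non-zero, and $\rho_{wP}=w\rho$.

As the zeros are simple, $\Psi/(1-e(c)e^\alpha)$ has no zeros over a generic distant point of $\alpha^\perp$. So crossing this hyperplane from the side where $(\alpha,Y)<0$ adds $\alpha$ to the vector attached to the chamber. This proves 1 and 2, and 1 implies $\rho\in\overline P$.

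Let $\lambda\in\cS\cap\overline P$. Letting $Y\to\lambda$ in \eqref{min} gives $-(\rho,\lambda)\leq0$. Both vectors lie in $\partial C$, so $\lambda=t\rho$ with $t>0$. Since $\cS$ is not contained in a ray, $P$ has a wall $\alpha^\perp$. Then $t=-(\lambda,\alpha^\vee)\in\Z$ by \eqref{refl}. Finally, for fixed $Y\in P$, an element of a $\mathcal W$-orbit in $\cS$ that minimizes $-(\lambda,Y)$ lies in $\overline P$.
\end{proof}

\begin{corollary}\label{cor:f}
Let $\Psi$ be special and $f\neq0$. Then no normal is orthogonal to $J$, and $f$ has no zeros in the upper half plane. If $A\in\SL_2(\Q)$ and $f|A$ has leading exponent $h>0$, then $f|A$ is a power series in $q^h$.
\end{corollary}

\begin{proof}
The reflection in a normal orthogonal to $J$ would give $f=-f$. If $f(\tau_0)=0$, Hurwitz's theorem gives zeros $(\tau,0,\omega)$ of $\Psi$ with $\tau\to\tau_0$ and $\operatorname{Im}\omega\to\infty$. By \eqref{far}, applied to $u_1$ and to $u_2$, they eventually lie on mirrors with normals orthogonal to $J$. This is impossible. The last claim is Proposition \ref{prop:den}(3) in the corresponding basis of $J$, for a chamber with $u_2\in\overline P$.
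\end{proof}

\section{Restrictions on the signature}

For odd $n$ we use a theorem of Vign\'eras \cite{V} (see also \cite{Br}): if a non-zero holomorphic modular form of half-integral weight for some $\Gamma_1(4N)$ has its exponents in finitely many square classes, then its weight is $1/2$ or $3/2$.

\begin{theorem}\label{thm:odd}
If $n\geq7$ is odd, every modular form of weight $n/2-1$ is zero.
\end{theorem}

\begin{proof}
Let $n$ be odd and $\Psi\neq0$. Choose coordinates such that $u_2^*$ is a multiple of a non-zero element of $\cS$. Rescale the quadratic form so that all $m$ in \eqref{FJ} are integers.

The matrices $A\in\SL_2(\Z)$ that act as elements of $\Gamma$ include some $\Gamma(N)$. This is clear if $\Gamma$ contains a discriminant kernel, as it does for an automorphic product. In general it follows from the congruence subgroup property of $\operatorname{Spin}(V)$, which has $\Q$-rank $2$ \cite{R,PR}. For $A$ in the metaplectic cover of $\Gamma(N)$ we have $f|A=\chi(A)f$ and $\phi_m|A=\chi(A)\phi_m$, where $\chi$ does not depend on $m$.

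Choose a sufficiently small even lattice $\Lambda\subset W$, independent of $m$. Then $\phi_m=\sum c_\gamma\Theta_\gamma$, where the $\Theta_\gamma$ are the theta series of the cosets of $\Lambda(m)$ in its dual, and $c_0=a(mu_2^*)$. The metaplectic group acts unitarily on the span of the $\Theta_\gamma$, taken as an orthonormal basis. If the lower left entry of $A$ is divisible by the level of $\Lambda(m)$, then $\Theta_0$ is an eigenvector of $A$. Eigenvectors that are not orthogonal have the same eigenvalue. So if $c_0\neq0$, the eigenvalue of $\Theta_0$ is $\chi(A)$.

Suppose $a(mu_2^*)$ and $a(m'u_2^*)$ are both non-zero. Let $d\equiv1\bmod N$ be positive and prime to $2mm'\det\Lambda$. It is the lower right entry of some $A\in\Gamma(N)$ whose lower left entry is divisible by the levels of $\Lambda(m)$ and $\Lambda(m')$. The multipliers of these two theta series differ by $\left(\frac{mm'}d\right)^{n-2}$ \cite[Proposition 2.1]{Shi}. As $n$ is odd, $\left(\frac{mm'}d\right)=1$ for all such $d$. Hence only primes dividing $2N$ divide $mm'$ to an odd power.

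So the non-zero series $\sum_{m\geq0}a(mu_2^*)q^m$ has its exponents in finitely many square classes. After exchanging $u_2$ and $u_2^*$ it is the boundary value $f$. Some $\phi_m$ is non-zero in the new coordinates, because $\cS$ is not contained in a ray. Thus $f$ has the multiplier of a theta series on some principal congruence subgroup. Vign\'eras' theorem applies to $f(N'\tau)$ for a suitable $N'$ and gives $k\leq3/2$.
\end{proof}

For a cycle shape $g=\prod\delta^{r_\delta}$ put $\eta_g(\tau)=\prod\eta(\delta\tau)^{r_\delta}$.

\begin{theorem}\label{thm:even}
Let $\Psi$ be special, $n>10$ and $f\neq0$. In a suitable basis of $J$, the function $f$ is a constant multiple of $\eta_g$ for one of the five cycle shapes in the introduction. In particular $n\in\{12,14,18,26\}$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:odd}, $k\geq5$ is an integer. Let $G\subset\operatorname{PSL}_2(\R)$ be the stabilizer of the line $\mathbb Cf$. It is a proper closed subgroup containing a finite index subgroup of $\operatorname{PSL}_2(\Z)$. Its Lie algebra is therefore a proper ideal, so $G$ is discrete and commensurable with $\operatorname{PSL}_2(\Z)$. In particular $G\subset\operatorname{PGL}_2(\Q)$, and its elliptic points have orders $l_j\in\{2,3,4,6\}$.

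Let $G$ have genus $\gamma$ and $r$ cusps. Let $\kappa_i$ be the order of $f$ at the $i$-th cusp, that is, the leading exponent $h$ times the width. If $h>0$, then $1/h$ is a period by Corollary \ref{cor:f}, hence a multiple of the width. So $\kappa_i\in\{0,1,\frac12,\frac13,\dots\}$. As $f$ has no other zeros, the valence formula reads
\[
\frac k2\,v=\sum_{i=1}^r\kappa_i,\qquad v=2\gamma-2+r+\sum_j\Big(1-\frac1{l_j}\Big).
\]
Thus $0<v\leq2r/5$, which forces $\gamma=0$ and $r\leq3$. For $r=3$ there is no elliptic point. For $r=2$ there is one, of order $2$, $3$ or $4$. For $r=1$ there are two, of orders $(2,3)$, $(2,4)$, $(2,6)$ or $(3,3)$. The solutions $(l_j;\kappa_i)$ with integral $k\geq5$ are listed below. Each is realized by the function and group in the same row.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|l|l|l|}\hline
k&(l_j;\kappa_i)&\text{function}&\text{groups}\\\hline\hline
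12&(2,3;1)&\eta^{24}&\Gamma(1)\\
8&(2;1,1),\ (2,4;1)&\eta_{1^82^8}&\Gamma_0(2),\ \Gamma_0(2)^+\\
6&(3;1,1),\ (2,6;1)&\eta_{1^63^6}&\Gamma_0(3),\ \Gamma_0(3)^+\\
6&(2,3;\frac12),\ (3,3;1)&\eta^{12}&\Gamma(1),\text{ its subgroup of index }2\\
6&(2;1,\frac12),\ (\ ;1,1,1)&\eta^{12}&\Gamma_0(2),\ \Gamma(2)\\
5&(\ ;1,1,\frac12),\ (2;1,\frac14)&\eta_{1^42^24^4}&\Gamma_0(4),\ \Gamma_0(4)^+\\\hline
\end{array}
\]
Here $+$ means that the Fricke involution is adjoined. In every case $G$ is a triangle group. So it is conjugate to the listed group by an element that matches the orders at the cusps. This element preserves $\mathbb P^1(\Q)$ and is therefore rational. After conjugation, a power of the quotient of $f$ by the listed function is a modular function without zeros or poles, hence constant.
\end{proof}

\section{Automorphic products of singular weight for $n>10$}

Let $\Psi$ be special with $n>10$. We choose $J$ and its basis so that $f=\eta_g=q+\cdots$, and let $N$ be the level of $g$. Rescaling the quadratic form rescales $\omega$ and leaves $\tau$ unchanged. So we may assume that the $m$ with $\phi_m\neq0$ generate $\Z$. Choose $P$ with $u_2\in\overline P$. Then $\rho=u_2$.

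We describe the simple roots by balls in $W_\R$, as Conway did for $\II_{25,1}$ \cite[Chapter 27]{CS}. The \emph{degree} of a positive root is $d=-(\alpha,u_2)$. It is positive by Corollary \ref{cor:f}. It is an integer because $\alpha$ is a difference of two elements of $\cS$. The degrees of the simple roots have greatest common divisor $1$, since $\cS$ lies in the group generated by $\rho$ and the simple roots. By Proposition \ref{prop:den}, the elements of $\cS$ with $m=1$ are the vectors $\rho+\alpha$ with $\alpha$ simple of degree $1$. These remarks hold in every basis of $J$ obtained by $\SL_2(\Q)$.

A simple root of degree $d$ has norm $2d$, and its mirrors have the normals
\[
\nu=u_2^*+x+\Big(\frac{x^2}2-\frac1d\Big)u_2+bu_1,\qquad b\in\frac{c+\Z}d,\qquad \nu^2=\frac2d .
\]
Let $X_d\subset W$ be the set of \emph{centres} $x$ that occur. Distinct simple roots satisfy
\begin{equation}\label{dist}
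(\nu_1,\nu_2)=\frac1{d_1}+\frac1{d_2}-\frac{(x_1-x_2)^2}2\leq0,
\end{equation}
and by \eqref{refl} this number is an integer if $d_1=1$.

In the basis $(-u_2,u_1)$ the boundary value is $f|S=i^{-k}N^{-k/2}\eta_g(\tau/N)$. The simple roots of degree $d'$ there have the normals
\[
\nu'=u_1^*+y+\Big(\frac{y^2}2-\frac1{Nd'}\Big)u_1-b'u_2,\qquad b'\in\frac{c'+\Z}{d'},
\]
and $(\nu,\nu')=(x,y)-b+b'$. Let $X_1^*$ be the set of centres $y$ with $d'=1$. By \eqref{refl}, $\phi_1$ has the coefficient $-e(b)$ at $x\in X_1$, and $\phi_1|S$ has the coefficient $-i^{-k}N^{-k/2}e(b')$ at $y\in X_1^*$. So for $v\in u_1^*+y+J$, formula \eqref{poisson} gives
\begin{equation}\label{dual}
\mean_{x\in X_1}e((\nu,v))=\begin{cases}N^{-k/2}&\text{if $v=\nu'$ with $d'=1$},\\0&\text{if }y\notin X_1^*.\end{cases}
\end{equation}
We call the basis $(u_1,u_2)$ \emph{integral} if $(\nu,\nu')\in\Z$ whenever $d=d'=1$.

\begin{lemma}\label{lem:basic}
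The degree of every simple root divides $N$, and $X_1$ and $X_1^*$ are non-empty. The closed balls of squared radius $2/d$ about the points of the sets $X_d$ cover $W_\R$. If $g\neq2^{12}$, the basis is integral.
\end{lemma}

\begin{proof}
By \eqref{trace},
\begin{equation}\label{tr2}
Ndd'(\nu,\nu')^2\in\Z.
\end{equation}
The rational $t$ with $Ndd't^2\in\Z$ form a group. It contains $1/d$, since we can vary $b$. So $d\mid Nd'$ for all $d'$, and hence $d\mid N$. Likewise $d'\mid N$. As $N$ is $1$ or a prime power, degree $1$ occurs in both bases.

The ball of a simple root consists of the $x$ with $(\lambda_x,\alpha)\geq0$. The balls are locally finite. If they did not cover $W_\R$, then $\overline P$ would contain an open part of $\partial C$. This contradicts Proposition \ref{prop:den}(3), since the rays through $\cS$ are dense.

For $N\leq3$ integrality follows from \eqref{tr2}. Let $g=1^42^24^4$ and suppose $(\nu,\nu')\notin\Z$ with $d=d'=1$. By \eqref{tr2} we can choose $b$ so that $(\nu,2\nu')=-1$. Reflecting, we see that $\mu=\nu+2\nu'$ is a normal of norm $2$, orthogonal to $u_1-2u_2$. The basis $(u_1-2u_2,u_2)$ belongs to the cusp $1/2$, where $\eta_g$ has leading exponent $1/2$. So the support at $u_1-2u_2$ contains $u_2/2$. Its reflection in $\mu$ has $m=1/2$, a contradiction.
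\end{proof}

\begin{proposition}\label{prop:integral}
If the basis is integral, then $g$ determines $\Psi$ up to equivalence.
\end{proposition}

\begin{proof}
After a rational unipotent transformation fixing $J$, we may assume that $0\in X_1$, with $b\in\Z$, and that $0\in X_1^*$. Integrality then shows that $b$, $b'$ and $(x,y)$ are integers for all $x\in X_1$ and $y\in X_1^*$. By \eqref{dual}, the periodic measure $\sum_{x\in X_1}\delta_x$ has the Fourier series
\[
N^{-k/2}\sum_{y\in X_1^*}e((y,\cdot)).
\]
So it is invariant under translation by every $x\in X_1$. Hence $X_1=\Lambda$ is a lattice of determinant $N^k$, and $X_1^*=\Lambda'$. By \eqref{dist} and its analogue in the second basis, $\Lambda$ and $\Lambda'(N)$ are even of minimum at least $4$.

Let $x\in X_d$ with $d>1$. By \eqref{tr2}, $d((x,y)-b)\in\Z$ for all $y\in\Lambda'$. So $c\in\Z$ and $dx\in\Lambda$. Together with \eqref{dist} this gives
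\[
X_d\subset Y_d:=\big\{x\in\Lambda'\cap\tfrac1d\Lambda:\ \tfrac12(x-l)^2\in\tfrac1d+\Z_{>0}\text{ for all }l\in\Lambda\big\}.
\]
As all $c$ are integers, \eqref{refl} and Proposition \ref{prop:den} show that $g$ and the sets $X_d$ determine $\Psi$.

Let $N>1$ and $x\in Y_N$. Its squared distance from $\Lambda$ exceeds $2$, and from any other point of $Y_N$ it is at least $4/N$. If $N=4$, its squared distance from a point of $Y_2$ is at least $1$ and lies in $\frac12+\Z$. So no ball with another centre contains $x$. Since the balls cover, $X_N=Y_N$.

\emph{The cases $N\leq3$.} Rank, level and determinant fix the genus of $\Lambda$. The Leech, Barnes--Wall and Coxeter--Todd lattices are the only lattices of minimum at least $4$ in these genera (see \cite[Chapter 12]{CS} and \cite{SSP}). This proves the claim.

For $N=4$ put $D=\Lambda'/\Lambda$ and $A=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. The coefficients of $\phi_1|A$ are, up to roots of unity, the Gauss sums $|D|^{-1}\sum_{\gamma\in D}e(\gamma^2+(\gamma,\beta))$. The non-zero ones have absolute value $|2D|^{-1/2}$. By \eqref{refl} this is also the absolute value of the leading coefficient of $f|A$, which is $1/4$ for $1^42^24^4$ and $1$ for $2^{12}$.

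\emph{The case $g=1^42^24^4$.} Here $|2D|=16$. So $E=\Lambda+2\Lambda'$ is even of rank $10$ and determinant $4$. Moreover $2E'\subset\Lambda$, and $E'$ has minimum at least $1$. The group $E'/E\cong\F_2^2$ has a non-zero class of integral norm, so $E$ is the even sublattice of $\Z^{10}$ or of $E_8\oplus\Z^2$. The minimum of $E'$ excludes the latter, and $E=D_{10}$.

Thus $\Lambda$ is the kernel of a map $D_{10}\to\F_2^4$, $(x_i)\mapsto\sum x_ip_i$. The ten points $p_i$ are distinct, since $\Lambda$ has minimum at least $4$. They sum to zero, since $(1,\dots,1)\in2E'$. The other six points of $\F_2^4$ also sum to zero, so no four of them do, and any five form an affine basis. Hence the configuration is unique up to affine maps, and $\Lambda$ is unique. The set $Y_2$ consists of vectors of odd norm in $\Z^{10}$, which have mutual squared distance at least $2$. The covering property gives $X_2=Y_2$.

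\emph{The case $g=2^{12}$.} Here $\Lambda=2\Lambda'$. So $\sqrt2\Lambda'$ is unimodular of rank $12$ and minimum at least $2$, hence equal to $D_{12}^+$. In the coordinate $v=\sqrt2x$ we have $\Lambda=2D_{12}^+$, and $Y_2$ is the set of $v\in\Z^{12}$ with exactly six odd entries. By \eqref{dist}, distinct points of $X_2$ have squared distance at least $4$.

The function $f=q-12q^3+\cdots$ has no term $q^2$. By Proposition \ref{prop:den}, $\phi_2$ therefore has one term $-1$ for each point of $X_2$, one term $+1$ for each pair of orthogonal simple roots of degree $1$, and no others. For the same reason the coefficient of $\phi_2|S$ at $0\in X_1^*$ vanishes. By \eqref{poisson} the two kinds of terms have equal density. As $D_{12}^+$ has $264$ vectors of norm $2$, the density of $X_2$ is $132/2^{12}$.

The integer points with five odd entries have density $792/2^{12}$, as do those with seven. Each has at most two points of $X_2$ at distance $1$, and two only if it is their midpoint. Each point of $X_2$ has $12$ neighbours of either kind, and $12\cdot132=2\cdot792$. By periodicity every such point has exactly two neighbours in $X_2$. So $X_2$ is invariant under $2\Z^{12}$, and its supports modulo $2$ form a Steiner system $S(5,6,12)$. By Witt's theorem this system is unique up to permutations of the coordinates, and these preserve $\Lambda$.
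\end{proof}

It remains to find an integral basis when $g=2^{12}$. Let $R$ and $R^\flat$ be the sets of normals of norm $2$ and $1$, and let $M$ be the lattice generated by $R$. By \eqref{trace}, the inner products $(R,R)$, $(R,R^\flat)$ and $2(R^\flat,R^\flat)$ are integral.

Put $J_\Z=\frac12\Z u_1+\Z u_2$. The group $\SL(J_\Z)$ fixes $f=\eta(2\tau)^{12}$ up to sign, so the description of the simple roots applies to all images of our basis under this group. Every normal is orthogonal to a primitive vector of $J_\Z$, and is conjugate to a simple normal there. Since $d\mid4$, every mirror has a normal in $R$ or $R^\flat$.

We need Shult's classification of cotriangular spaces \cite{Shu,H}. Call two vectors of a symplectic space over $\F_2$ adjacent if they are not orthogonal. Let $\Delta$ be a finite connected set that contains the sum of any two adjacent elements. Identify \emph{twins}, that is, elements with the same neighbours. Then $\Delta$, with its triples $\{\alpha,\beta,\alpha+\beta\}$ of adjacent elements, becomes one of the following:
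\begin{itemize}
\item the non-zero vectors of a non-degenerate symplectic space,
\item the non-singular vectors of a quadratic form on such a space,
\item the two-element subsets of a set $\Omega$, with the triangles as triples.
\end{itemize}
In the first two cases non-adjacent points share at least a third of their neighbours. Indeed, in dimension $2r$ the proportion is $1/2$ or $(2^{r-2}\pm1)/(2^{r-1}\pm1)$, where connectedness requires $r\geq3$ for the minus sign.

\begin{lemma}\label{lem:nonint}
Let $g=2^{12}$ and suppose the basis is not integral. Then the bilinear form on $M$ has rank $10$ modulo $2$, and $J\cap M'\subset M+2M'$.
\end{lemma}

\begin{proof}
Call the linear form $-(v,\cdot)$ on $J$ the \emph{height} of $v\in V$. For primitive $A\in\operatorname{Hom}(J_\Z,\Z)$ let $R_A$ be the set of elements of $R$ of height $A$. In a basis adapted to $A$ these are the normals $\nu$ of degree $1$, because their reflections send $\rho$ to a vector with $m=1$. So if $\alpha\in R_A$ and $j$ generates $J_\Z\cap\ker A$, then
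\begin{equation}\label{step}
\alpha+tj\in R_A\iff t\in2\Z .
\end{equation}
Below, $A,B$ denotes a basis of $\operatorname{Hom}(J_\Z,\Z)$.

\emph{Step 1: reduction modulo $2$.} Let $\tilde M$ be the even lattice generated by $J_\Z$ and all $R_A$. Let $\nu$ be a simple normal of height $A$ and degree $2$ or $4$, and put $\mu=\nu\in R^\flat$ or $\mu=2\nu\in R$ accordingly. Then $(\mu,\tilde M)\subset\Z$ and $\sigma_\mu v=v-(v,\mu)2\nu$. Given $\beta\in R_B$, we can shift $\mu$ by an element of $J_\Z$ to a normal with $(\mu,\beta)=-1$. Then $\beta+2\nu\in R_{B+2A}$. So $2\nu\in\tilde M$, and $\sigma_\mu$ preserves $\tilde M$. It follows that $R\subset\tilde M$, that is, $\tilde M=M+J_\Z$.

Let $\overline M=\tilde M/(\tilde M\cap2\tilde M')$, a non-degenerate symplectic space, and let $\Delta_A$ be the image of $R_A$. For $v\in\tilde M$ of height $B$, formula \eqref{dual} says
\begin{equation}\label{dual2}
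\mean_{\alpha\in R_A/J}(-1)^{(\alpha,v)}=\begin{cases}2^{-6}&\text{if }v\in R_B,\\0&\text{if }v\notin R_B+J.\end{cases}
\end{equation}
By \eqref{step}, such a $v$ of norm $2$ lies in $R_B$ exactly when this mean is $2^{-6}$. That condition depends only on the class of $v$ in $\overline M$.

The lattice $\tilde M$ has an orthogonal summand $\II_{2,2}$ containing $J_\Z$, on which $\SL(J_\Z)$ acts. The vectors of norm $2$ and height $B$, modulo $2J_\Z$, are parametrized by a vector in the complement and an integer modulo $2$. They are equidistributed over the classes in $\overline M$ that they meet, with a density independent of $B$. They meet the same classes for $B$ and $B+2A$, since $\Gamma(2)$ acts trivially on $\overline M$. Hence $\Delta_B=\Delta_{B+2A}$, and $\Delta_B$ depends only on $B$ modulo $2$. We obtain three sets $\Delta_1,\Delta_2,\Delta_3$ and a number $s>0$ with
\begin{equation}\label{s}
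\sum_{\gamma\in\Delta_i}(-1)^{(\gamma,\beta)}=s\qquad(\beta\in\Delta_j,\ j\neq i).
\end{equation}
By double counting, the three sets have the same size, say $2p+s$. Each element has $p$ neighbours in each of the other two sets. As the basis is not integral, $p>0$.

\emph{Step 2: counting.} Let $\alpha\in R_A$ and $\beta\in R_B$. By \eqref{step} we may assume $(\alpha,\beta)\in\{-1,0\}$ without changing their classes. In the first case $\alpha+\beta\in R_{A+B}$.

In the second case $\alpha+\beta\notin R_{A+B}+J$. Indeed, suppose $\gamma=\alpha+\beta+j\in R_{A+B}$. Then $A(j)$ and $B(j)$ are integers with sum $1$. By \eqref{step} and symmetry we may assume $A(j)=0$ and $B(j)=1$. But then $\sigma_\beta\gamma=\alpha+j\in R_A$, contrary to \eqref{step}.

For $\alpha\in\Delta_i$ and $\beta\in\Delta_j$ with $j\neq i$, formulas \eqref{dual2} and \eqref{s} now give
\[
\sum_{\substack{\gamma\in\Delta_i\\(\gamma,\alpha)=1}}(-1)^{(\gamma,\beta)}
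=\frac12\sum_{\gamma\in\Delta_i}\big((-1)^{(\gamma,\beta)}-(-1)^{(\gamma,\alpha+\beta)}\big)
=\begin{cases}0&\text{if }(\alpha,\beta)=1,\\s/2&\text{if }(\alpha,\beta)=0.\end{cases}
\]
Summing over $\beta\in\Delta_j$ shows that $\alpha$ has $(p+s)/2$ neighbours in $\Delta_i$. Hence non-adjacent $\alpha,\beta$ have $p/4$ common neighbours in $\Delta_i$.

Let $\Delta_0$ be the set of sums of two adjacent elements of the same $\Delta_i$, and put $\Delta=\Delta_0\cup\dots\cup\Delta_3$. Take $\delta=\alpha_1+\alpha_2\in\Delta_0$, say with $\alpha_1,\alpha_2\in\Delta_1$. A neighbour $\beta\in\Delta_2$ of $\delta$ is adjacent to exactly one summand, say $\alpha_1$. Then $\beta+\alpha_1\in\Delta_3$ is adjacent to $\alpha_2$, so $\beta+\delta\in\Delta_2$. Thus the transvection in $\delta$ preserves $\Delta_2$, and likewise $\Delta_3$. It then preserves $\Delta_1$, which consists of the sums of adjacent elements of these two sets, and hence $\Delta_0$. So $\Delta$ is closed under sums of adjacent elements.

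Adding $\alpha$ permutes the neighbours of $\alpha$. For non-adjacent $\alpha,\beta$ as above, adding $\alpha$ or $\beta$ permutes their common neighbours, moving them through all four heights modulo $2$. Therefore $\alpha$ has $3p+s$ neighbours in $\Delta$ and shares exactly $p$ of them with $\beta$. In particular $\Delta$ is connected.

\emph{Step 3: the structure of $\Delta$.} As $p/(3p+s)<1/3$, we are in the third case of Shult's theorem. The group generated by the transvections is transitive on $\Delta$ and fixes every difference $r$ of twins. So all twin classes have the same size $w$, we have $p=4w$, and $\Delta+r=\Delta$. The height of $r$ is zero modulo $2$. Otherwise two of $\Delta_1,\Delta_2,\Delta_3$ would contain a pair of twins, contrary to Step 2.

Since heights are additive, we can colour $\Omega$ by $\F_2^2$ so that the height of a pair is the sum of its colours. Suppose two given colours occur. Counting the $p=4w$ neighbours of such a pair in another $\Delta_i$ shows that the remaining two colours are used four times in total. If all four colours occurred, then $|\Omega|=8$ and every element would have $12w=3p$ neighbours, which is false. As all non-zero heights occur, exactly three colours are used, four times each. So $|\Omega|=12$, and the Gram matrix of $\Delta$ has rank $10$.

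Let $j\in J_\Z$. Split the points of $\Omega$ whose colour is odd on $j$ into pairs of equal colour, and let $j'$ be the sum of corresponding elements of $\Delta$. Then $j-j'$ is orthogonal to $\Delta$ and to $J_\Z$, so $j=j'$ in $\overline M$. Thus $\Delta$ spans $\overline M$ and $J_\Z\subset M+2M'$. Since $J\cap M'=J_\Z$, both claims follow.
\end{proof}

\begin{theorem}\label{thm:five}
Every special form with $n>10$ is equivalent to exactly one of the five products $\Psi_g$.
\end{theorem}

\begin{proof}
We first show that some plane with non-zero boundary value has an integral basis. Suppose not. Then Lemma \ref{lem:nonint} applies to every such plane. Fix one of them and write $M\otimes\Z_2=M_0\oplus M_1$, where $M_0$ is unimodular of rank $10$ and $M_1\subset2M_1'$. As $M_1$ has rank $6$, its dual contains a primitive isotropic vector. Approximate it by a rational isotropic vector and clear odd denominators. This gives an isotropic $u\in M'$ with $u\notin M+2M'$.

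Take a plane through $u$ with non-zero boundary value. For the scaling attached to this plane, the set of normals of norm $2$ is a rational multiple of $R$ or of $R^\flat$. In the first case Lemma \ref{lem:nonint} gives $u\in M+2M'$, which is false. In the second case there are ten vectors in $R^\flat$ whose doubled Gram matrix has odd determinant. There are also ten vectors in $R$ whose Gram matrix has odd determinant. In the Gram matrix of all twenty, double the columns belonging to $R^\flat$. The result is block triangular and invertible modulo $2$. This contradicts $\dim V=16$.

By Proposition \ref{prop:integral} there is at most one equivalence class for each $g$. The twisted denominator function $\Psi_g$ has boundary value $\eta_g$ \cite{B92} and is a holomorphic automorphic product of singular weight \cite{S06,WW1}. It remains to separate the two forms with $n=14$. For $g=1^63^6$ the set $X_3=Y_3$ is non-empty, so two normals have norms with ratio $3$. For $g=2^{12}$ every such ratio is a square or twice a square.
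\end{proof}

\section{Explicit construction of a product of weight $3/2$}

Write $\II_{2,2}=I\oplus I^*$ with isotropic lattices $I,I^*$ of rank $2$. In this section
\[
M=\II_{2,2}\oplus\Z^3,\qquad
L=I+2M=(I\oplus2I^*)\oplus(2\Z)^3\cong\II_{1,1}(2)^2\oplus A_1(2)^3 .
\]
The dual $L'$ consists of the vectors $x/2$ with $x\in I\oplus2I^*\oplus\Z^3$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\Z^3$. Their sum $\xi$ is a characteristic vector of $M$.

By an \emph{input} we mean a weakly holomorphic modular form $F=\sum f_\gamma\e_\gamma$ of weight $-3/2$ for the Weil representation of $L$. Here $f_\gamma=\sum c(\gamma,m)q^m$ with $m\in\Z-\gamma^2/2$. If the principal part is integral, Borcherds' product has weight $c(0,0)/2$, and its order along $\lambda^\perp$ is $\sum_{t\geq1}c(t\lambda,-t^2\lambda^2/2)$ for primitive $\lambda\in L'$ \cite[Theorem 13.3]{B98}.

The theta decomposition identifies inputs with weakly holomorphic Jacobi forms of weight $0$ and index $(2\Z)^3$ with values in the Weil representation $\rho_0$ of $I\oplus2I^*$. We use the functions
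\begin{gather*}
\theta_2(\tau,z)=\sum_{y\in\Z+1/2}q^{y^2/2}e(yz),\qquad
\theta_3(\tau,z)=\sum_{y\in\Z}q^{y^2/2}e(yz),\\
\theta_4(\tau,z)=\theta_3(\tau,z+1/2),
\end{gather*}
and write $\theta_a(\tau)=\theta_a(\tau,0)$. A \emph{frame} is a triple $v=(v_1,v_2,v_3)$ with $v_i=\epsilon_i+j_i$, where $j_i\in I$ and $j_1+j_2+j_3=0$.

\begin{lemma}\label{lem:frame}
For every frame $v$ there is an input $F_v$ with $f_{x/2}=\pm\eta^{-3}$ if $x^2\equiv1\bmod8$ and $x\equiv v_i\bmod2M$ for some $i$, and with $f_{x/2}=0$ otherwise.
\end{lemma}

\begin{proof}
The $v_i$ are orthonormal with sum $\xi$. So their orthogonal complement $H$ in $M$ is even and unimodular. It contains $I$, hence $L\subset L_v=H\oplus\bigoplus2\Z v_i$.

The group $\SL_2(\Z)$ permutes the three quotients $\theta_a(\tau,z)/\theta_a(\tau)$ as Jacobi forms of weight $0$. Also $\theta_2(\tau)\theta_3(\tau)\theta_4(\tau)=2\eta(\tau)^3$. So the sum over the six permutations
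\[
\frac1{2\eta(\tau)^3}\sum_{\{a,b,c\}=\{2,3,4\}}\theta_a(\tau,z_1)\theta_b(\tau,z_2)\theta_c(\tau,z_3)
\]
is a Jacobi form of weight $0$ and index $(2\Z)^3$. It defines a vector valued form for $L_v$. If one coordinate of $y\in(\frac12\Z)^3$ lies in $\Z+\frac12$ and the others are integers $y',y''$, the component at $\sum y_iv_i$ is
\[
\tfrac12\big((-1)^{y'}+(-1)^{y''}\big)\eta^{-3}.
\]
All other components vanish. For $x\in2H+2\sum y_iv_i$, the condition $y'\equiv y''\bmod2$ is equivalent to $x^2\equiv1\bmod 8$. Pulling back to $L_v'/L$ and extending by zero gives $F_v$.
\end{proof}

The second ingredient is obtained by the usual lift from a subgroup $\Gamma_0(N)$ (cf.\ \cite{B00,S06}).

\begin{lemma}\label{lem:F0}
There is an input $F_0$ with $c(0,0)=3$ and principal part
\[
\frac12\,q^{-1/8}\sum_{\gamma^2/2\,\equiv\,1/8\bmod1}\e_\gamma\;-\;q^{-1/2}\e_\xi .
\]
\end{lemma}

\begin{proof}
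Both $\theta_3(4\tau)^2$ and $\theta_3(2\tau)^2=\theta_3(4\tau)^2+\theta_2(4\tau)^2$ have weight $1$ and character $\left(\frac{-4}\cdot\right)$ on $\Gamma_0(8)$. So
\[
t(\tau)=\frac{\theta_3(4\tau)^2}{\theta_3(4\tau)^2-\theta_2(4\tau)^2}=\frac{\theta_3(4\tau)^2}{\theta_4(2\tau)^2}
\]
is invariant under $\Gamma_0(8)$ and holomorphic on the upper half plane. Let $\Theta(\tau,z)$ be the theta series of $(2\Z)^3$, so that $\Theta(\tau,0)=\theta_3(4\tau)^3$. Then $\varphi=t(\tau)\Theta(\tau,z)/\Theta(\tau,0)$ is a weakly holomorphic Jacobi form of weight $0$ for $\Gamma_0(8)$. The vector $\e_0$ of $\rho_0$ is fixed by $\Gamma_0(2)$, and $\rho_0(S^{-1})\e_0=\frac14\sum_\beta\e_\beta$. Therefore
\[
\sum_{A\in\Gamma_0(8)\backslash\SL_2(\Z)}(\varphi|A)\,\rho_0(A^{-1})\e_0
\]
defines an input. The cosets belonging to a cusp contribute its width times those terms of one summand that satisfy $m\in\Z-\gamma^2/2$. There are four cusps.
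\begin{itemize}
\item The cusp $\infty$ has width $1$. It contributes no pole, and it contributes $1$ to $c(0,0)$.
\item The cusp $1/4$ has width $1$. The matrix $\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$ exchanges the theta series of $2\Z$ and $2\Z+1$, up to a common factor. The contribution is
\[
-\theta_2(4\tau)^{-1}\theta_4(2\tau)^{-2}\,\e_\xi=\big(-\tfrac12q^{-1/2}+O(q^{1/2})\big)\e_\xi .
\]
\item The cusp $1/2$ has width $2$. There $\theta_3(2\tau)$ vanishes and $\theta_3(4\tau)$ does not, so $t$ has the value $1/2$. It contributes no pole, and it contributes $2\cdot\frac12=1$ to $c(0,0)$.
\item The cusp $0$ has width $8$. We have $t(-1/\tau)=\frac12\theta_3(\tau/4)^2/\theta_2(\tau/2)^2$, and $\Theta$ becomes a multiple of the theta series of $(\frac12\Z)^3$. So each component receives the admissible terms of
\[
8\cdot\frac14\cdot\frac1{2\,\theta_3(\tau/4)\,\theta_2(\tau/2)^2}=\frac14q^{-1/8}-\frac12+O(q^{1/8}).
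\]
\end{itemize}
The constant term is $1+1-\frac12=\frac32$. We let $F_0$ be twice this input.
\end{proof}

\begin{theorem}\label{thm:new}
Let $j,j'$ be a basis of $I$. Let $v$ run through the four frames for which $(j_1,j_2,j_3)$ is $(0,0,0)$ or a cyclic shift of $(j,j',-j-j')$. Then
\[
F=F_0+\frac12\sum_vF_v
\]
has integral principal part. Its Borcherds product is holomorphic of singular weight $3/2$.
\end{theorem}

\begin{proof}
Let $x/2\in L'$ with $x^2\equiv1\bmod8$. The norms in $I\oplus2I^*$ are divisible by $4$, so the component of $x$ in $\Z^3$ has exactly one odd entry. Thus $x$ lies in one of the twelve classes of $\bigcup_i(\epsilon_i+I)$ modulo $2M$. The vectors of the four frames represent each of these classes once. By Lemmas \ref{lem:frame} and \ref{lem:F0},
\[
c(x/2,-1/8)=\tfrac12\pm\tfrac12\in\{0,1\}.
\]
The only other term of the principal part is $-q^{-1/2}\e_\xi$. It does not contribute to the divisor: all vectors in $\xi+L$ have norm $3$ modulo $4$, so none has norm $1$. Hence the product is holomorphic. The $F_v$ have no $\e_0$-component, so $c(0,0)=3$ and the weight is $3/2$.
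\end{proof}

\begin{theorem}\label{thm:main}
Let $n\geq3$. The following are equivalent.
\begin{enumerate}
\item Some even lattice of signature $(n,2)$ carries a holomorphic automorphic product of singular weight.
\item There is a special form in signature $(n,2)$.
\item $n\in\{3,4,5,6,8,10,12,14,18,26\}$.
\end{enumerate}
The lattice in 1 can be chosen of square free level if and only if $n\in\{4,6,8,10,14,18,26\}$.
\end{theorem}

\begin{proof}
Clearly 1 implies 2. Theorems \ref{thm:odd} and \ref{thm:even} show that 2 implies 3. Products exist for $n=3$ by \cite{GN}, for $n=5$ by Theorem \ref{thm:new}, and for $n=12$ by \cite{DSW,WW1}. For the remaining seven values they exist on lattices of level $1$ or prime level \cite{S06,DHS}.

A lattice of square free level has even rank, which excludes $n=3,5$. Over $\Z_2$ it is a sum of even unimodular planes scaled by $1$ or $2$. So its signed discriminant is $1$ or $-3$ modulo squares in $\Q_2$. For $n=12$, the proof of Proposition \ref{prop:integral} shows that $V$ is similar to $(\II_{2,2}\oplus\Lambda)\otimes\Q$ with $\det\Lambda=2^{10}$. This space has signed discriminant $-1$, so it contains no lattice of square free level, even after rescaling.
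\end{proof}

\end{document}
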